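\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\newcommand{\ATEH}{\mathcal{ATEH}}
\newcommand{\TEH}{\mathcal{TEH}}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Wh}{\operatorname{Wh}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title{The quasi-isometry classification of limit groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Messerla placed Sela's limit groups in a class of relatively hyperbolic groups with an elementary hierarchy, and showed that this class is closed under quasi-isometry. In this paper the groups in that class are classified up to quasi-isometry. The classification is effective. In particular, there is an algorithm which decides whether two limit groups are quasi-isometric.
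\end{abstract}

\section{Introduction}

A basic aim of geometric group theory is to sort groups into quasi-isometry classes, and splittings break this problem into smaller ones. Papasoglu and Whyte showed that two accessible groups with infinitely many ends are quasi-isometric exactly when they have the same quasi-isometry types of $1$--ended factors \cite{PW}. For $1$--ended hyperbolic groups, Cashen and Martin built a complete invariant from the JSJ decomposition \cite{CMar}, extending work of Malone \cite{Mal}. They assume that the rigid vertex groups are quasi-isometrically rigid relative to their edge groups, and they take the relative quasi-isometries of those groups as input. The assumption holds for free vertex groups by Cashen and Macura \cite{CMac}, and for surface groups by Kapovich and Kleiner \cite{KK}. In these two settings, when there are no hanging vertices, Shepherd and Woodhouse \cite{SW} and Taam and Touikan \cite{TT} showed that quasi-isometry implies commensurability. More recently, Ha\"issinsky and Luo classified Kleinian groups in terms of their boundaries \cite{HL}.

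Limit groups arose in Sela's work on the Tarski problem \cite{Sel}, and their isomorphism problem was solved in \cite{BKM}. Messerla began the study of their quasi-isometries \cite{M}. He introduced a class $\ATEH$, which contains the limit groups and the hyperbolic graphs of free groups with cyclic edge groups, and proved that it is closed under quasi-isometry. This leaves the question of which groups in the class are quasi-isometric to each other. The results above do not answer it, since a rigid vertex group of a limit group may itself have a long hierarchy, and the edge groups may be abelian of any rank. Our main result is the following.

\begin{theorem}\label{Main}
There is an algorithm which, given finite presentations of two groups in $\ATEH$, decides whether they are quasi-isometric. In particular, the quasi-isometry problem for limit groups is decidable.
\end{theorem}

The algorithm comes from a classification. Every group in $\ATEH$ has a finite index subgroup in the torsion-free subclass $\TEH$, and by \cite{PW} it is enough to treat $1$--ended groups. A \emph{match} between two edges of JSJ trees is a linear isomorphism between the real spans of their edge groups. A \emph{matching system} is a groupoid of matches which is finite modulo the groups.

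\begin{theorem}\label{Classification}
Let $G,G'\in\TEH$ be $1$--ended, and neither abelian nor closed surface groups. Then $G$ and $G'$ are quasi-isometric if and only if their JSJ trees are joined by a matching system in which every match extends at both endpoints.
\end{theorem}

At a rigid vertex, a match must extend to a commensuration, that is, an isomorphism between finite index subgroups. At a hanging vertex, the same kinds of oriented boundary curves must occur. At an abelian vertex, the match must extend to a real linear map which preserves the densities of the edge cosets. Definition \ref{Extends} makes this precise. Corollary \ref{Irrational} shows that rational linear maps would not be enough.

Most of the work concerns rigid vertices. The next theorem verifies the assumption of Cashen and Martin in this class, with a computable bound, and describes the relative quasi-isometry types algebraically.

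\begin{theorem}\label{RigidIntro}
A pattern-preserving quasi-isometry between rigid vertex groups of groups in $\TEH$ is at finite distance from a quasi-isometry whose constants can be computed from the groups alone. If such a map exists, then there is a pattern-preserving commensuration.
\end{theorem}

Thus existence of such a map can be certified by a commensuration, and non-existence by inspecting a large ball.

Section \ref{Prelims} collects coarse geometry with computable constants, and Section \ref{Splittings} reviews JSJ trees and Whitehead graphs. The first half of Theorem \ref{RigidIntro} is proved in Section \ref{Rigid}. In Section \ref{Comm} the second half is deduced from a version of Leighton's covering theorem. Section \ref{Class} treats the abelian and hanging vertices and proves Theorems \ref{Main} and \ref{Classification}.

\section{Preliminaries}\label{Prelims}

Following \cite{M}, a group is in $\ATEH$ if it is hyperbolic relative to virtually abelian subgroups and has a finite hierarchy over elementary subgroups, relative to the $1$--ended peripheral subgroups, ending in virtually free, virtually abelian and virtually Fuchsian groups. It is in $\TEH$ if it is also torsion-free with abelian peripheral subgroups. Unless stated otherwise, the peripheral subgroups of $G\in\TEH$ are its maximal non-cyclic abelian subgroups, and $\partial G$ is the Bowditch boundary.

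\begin{theorem}[\cite{M}]\label{Messerla}
The class $\ATEH$ is closed under quasi-isometry. Its members are LERF and virtually in $\TEH$. Let $G\in\TEH$.
\begin{enumerate}
\item Alternately taking Grushko and JSJ decompositions gives a finite hierarchy of groups in $\TEH$, ending in free, abelian and closed surface groups. Its length is the \emph{depth} of $G$.
\item $G$ has a finite hierarchy over cyclic (possibly trivial) subgroups, ending in trivial groups and abelian groups of rank at least two.
\item Finitely generated subgroups of $G$ are relatively quasi-convex, and so are undistorted and toral relatively hyperbolic.
\end{enumerate}
\end{theorem}

For (2) we have continued the hierarchy of \cite[Theorem 1.5]{M} through the free and surface groups.

\begin{lemma}\label{Distortion}
Given generators of a subgroup $S$ of $G\in\TEH$, one can compute constants for the quasi-isometric embedding $S\to G$.
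\end{lemma}
\begin{proof}
By \cite[Section 7]{M}, $G$ is virtually a relatively quasi-convex subgroup of a compact special toral relatively hyperbolic group. Relatively quasi-convex subgroups of such groups are virtual retracts \cite[Theorem 1.3]{CDW}. So some finite index subgroup of $G$ retracts onto a finite index subgroup of $S$. A search finds such a retraction, and its Lipschitz constant gives the bound.
\end{proof}

A constant is \emph{uniform} if it can be computed from presentations of the groups involved, generators of the subgroups involved, and uniform constants already chosen. In particular it does not depend on the quasi-isometry $f$ being studied. We write $x\approx y$ if $d(x,y)$ has a uniform bound. The word \emph{bounded} on its own allows dependence on $f$.

A \emph{coset} is a left coset of one of finitely many finitely generated subgroups fixed by the context. It is non-abelian if that subgroup is. A coset of a maximal abelian subgroup is a \emph{flat}, and a flat of rank one is a \emph{line}. For flats we use one subgroup from each conjugacy class.

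Fix finitely many orbits of flats, including all flats of rank at least two. Then $G$ is hyperbolic relative to their stabilizers \cite{Dah}, with computable constants \cite{DG}. Let $\pi_F$ be nearest point projection to a flat $F$. The following facts are standard.

\begin{lemma}[\cite{DS,Sis,Ger}]\label{Proj}
Let $F$ be one of these flats.
\begin{enumerate}
\item The map $\pi_F$ is coarsely Lipschitz, and the other flats have uniformly bounded image. If $\pi_F(x)$ and $\pi_F(y)$ are far apart, uniform quasi-geodesics from $x$ to $y$ pass uniformly near both. Uniform quasi-geodesics with endpoints near $F$ stay near $F$.
\item A uniform quasi-isometry taking $F$ to finite distance from a flat $F'$ takes it uniformly near $F'$, and commutes with the projections up to uniform error.
\item Compactify $G$ by the Bowditch boundary for these flats. Uniform quasi-geodesics missing a large ball about $1$ have small diameter in the compactification. A set with bounded projection to $F$ does not accumulate at the parabolic point of $F$.
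\end{enumerate}
\end{lemma}

\begin{definition}[Patterns and control]
A \emph{pattern} in $G$ is a family of cosets indexed by a $G$-set with finitely many orbits, the stabilizer of each index acting transitively on its coset. A quasi-isometry $f:G\to G'$ \emph{preserves} two patterns if there is a bijection $Z\mapsto Z'$ with $f(Z)$ at bounded Hausdorff distance from $Z'$, independently of $Z$. We say $f$ is \emph{controlled on} a coset $Z$ if $f|_Z$ is at finite distance from a uniform quasi-isometry $f_Z$ onto a coset $Z'$, and \emph{controlled} if it is controlled on $G$.
\end{definition}

\begin{lemma}\label{Cosets}
Let $f:G\to G'$ be a quasi-isometry between groups in $\TEH$, and let $Z$ be a coset.
\begin{enumerate}
\item If $Z$ is non-abelian and $f$ is controlled on $Z$, then $f_Z$ is unique up to uniform error.
\item Suppose also that $Y$ is a non-abelian coset in a finite neighborhood of $Z$, and that $f$ takes its limit set to that of a coset $Y'$. Then $Y$ is uniformly near $Z$, and $f_Z$ induces a uniform quasi-isometry $f_Y:Y\to Y'$.
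\item Let $F$ be a flat. If the stabilizers of $Z$ and $F$ meet trivially, then $\pi_F(Z)$ is uniformly bounded. Otherwise $\pi_F|_Z$ is uniformly close to the projection of $Z$ onto one of its own flats $F_Z$.
\item Let $G$ and $G'$ act on graphs $\Gamma$ and $\Gamma'$, freely on vertices and with uniformly many vertex orbits. Map the vertices equivariantly to the groups, and suppose that edges have uniformly bounded length. If an isomorphism $\Gamma\to\Gamma'$ is at finite distance from $f$, then $f$ preserves the patterns given by the components, and is controlled on each component.
\end{enumerate}
\end{lemma}
\begin{proof}
A non-abelian subgroup contains two non-commuting loxodromic elements. The cosets of the cyclic groups they generate are uniformly Morse by Lemma \ref{Proj}(1). A uniform quasi-isometry of $Z$ at finite distance from the identity keeps each of these cosets uniformly near itself. Every point is the coarse intersection of two of them, which gives (1).

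A uniformly Morse quasi-geodesic with endpoints in the limit set of an undistorted coset lies uniformly near that coset. Since $Y$ and $Y'$ are covered by such quasi-geodesics, they lie uniformly near $Z$ and $Z'$. The same argument inside $Z'$ and $Z$, applied to the images under $f_Z$ and its inverse, gives (2).

For (3), suppose $\pi_F(Z)$ is large. By Lemmas \ref{Distortion} and \ref{Proj}(1), it is uniformly near $Z\cap N_R(F)$, and any two points of this set are joined by a path in $Z\cap N_{R'}(F)$, for uniform $R,R'$. Label each point of the latter set by a short element carrying it into $F$ by right multiplication. Points with equal labels differ by an element of both stabilizers. So the intersection of the stabilizers acts with a uniformly bounded fundamental domain. If the intersection is non-trivial, an orbit is a flat $F_Z$, and geodesics of $Z$ from $z$ to $F_Z$ first come near $F_Z$ close to $\pi_F(z)$.

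In (4) the graphs belong to a computable finite list, and each component is uniformly quasi-isometric to a coset of its stabilizer.
\end{proof}

Suppose $f$ preserves a non-empty pattern of non-abelian cosets and is controlled on each member. Call two members $Y_1,Y_2$ \emph{linked} if, for points $x_i\in Y_i$, the distance from $f_{Y_1}(x_1)$ to $f_{Y_2}(x_2)$ has a computable bound which may depend on the $Y_i$ and $x_i$ but not on $f$. This is an equivalence relation. The maps $f$ we consider always form a class closed under precomposition with $G$.

\begin{lemma}\label{Link}
If all members are linked, and the same holds for quasi-inverses, then $f$ is controlled.
\end{lemma}
\begin{proof}
There are finitely many orbits of tuples $(Y_1,x_1,Y_2,x_2)$ with $d(x_1,x_2)\le1$. So the maps $f_Y$ combine to a uniformly coarsely Lipschitz map. The same holds for the quasi-inverse, and the two maps are uniformly inverse by Lemma \ref{Cosets}(1). That lemma, applied with the constants of $f$, also shows that the combined map is at finite distance from $f$.
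\end{proof}

\section{Splittings}\label{Splittings}

A pattern in $H\in\TEH$ is \emph{filling} if $H$ has no non-trivial splitting over an abelian (possibly trivial) subgroup in which the stabilizers of the members and all non-cyclic abelian subgroups are elliptic.

\begin{definition}[Rigid pair]
A \emph{rigid pair} $(H,\F)$ is a non-abelian group $H\in\TEH$ with a filling pattern $\F$ of flats which contains all flats of rank at least two. We exclude the fundamental group of a compact surface with its pattern of boundary lines.
\end{definition}

\begin{theorem}[\cite{Bow,Hau,HH}]\label{NoCut}
The Bowditch boundary $\partial(H,\F)$ of a rigid pair is connected, has no cut point, and is not separated by the fixed points of a loxodromic element.
\end{theorem}

For a group acting on a tree, $X_v$ and $X_e$ denote the cosets associated with a vertex and an edge.

\begin{theorem}[\cite{GL,HH,DT}]\label{JSJ}
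Let $G\in\TEH$ be $1$--ended and non-abelian, and let $T$ be its JSJ tree of cylinders. If $G$ is a closed surface group, $T$ is a point, which we regard as hanging. Otherwise $T$ is non-trivial and minimal, and each edge joins an \emph{abelian} vertex, whose stabilizer is maximal abelian, to a vertex $v$ of one of two kinds:
\begin{enumerate}
\item \emph{hanging}: $G_v$ is the fundamental group of a compact surface, and the edges at $v$ correspond to the boundary lines;
\item \emph{rigid}: the edges at $v$ correspond to distinct flats of $G_v$, and these together with all flats of rank at least two make $G_v$ a rigid pair.
\end{enumerate}
The JSJ and Grushko decompositions are computable. A quasi-isometry $G\to G'$ induces a type-preserving isomorphism of JSJ trees, and takes each $X_v$ and $X_e$ to bounded Hausdorff distance from the corresponding coset.
\end{theorem}

For the last statement, flats of rank at least two are preserved by \cite{DS}, so \cite[Corollary 1.3]{HH} gives an isomorphism matching the limit sets of vertex groups. Lemmas \ref{Proj}(2) and \ref{Cosets}(2), applied with the constants of $f$, give the bound for vertices. Each $X_e$ is the coarse intersection of two vertex cosets.

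Let $H$ act minimally on a non-trivial tree with abelian edge groups and with non-cyclic abelian subgroups elliptic. Given a pattern, an \emph{axis} is the axis of a hyperbolic element in the stabilizer of a member. The \emph{Whitehead graph} $\Wh(v)$ has the edges at $v$ as vertices, and has an edge for each axis through $v$.

\begin{lemma}\label{Whitehead}
If the pattern is filling, then either $\Wh(v)$ is connected or all its components have non-abelian stabilizer. Every edge of the tree lies on an axis.
\end{lemma}
\begin{proof}
Suppose a proper component has abelian stabilizer. Equivariantly detach its edges from $v$ and attach them to a new vertex, joined to $v$ by a new edge. No axis crosses a new edge. Collapsing the old edges gives a non-trivial abelian splitting in which every element of each pattern stabilizer is elliptic. These stabilizers are finitely generated, so they are elliptic, a contradiction. An edge on no axis would be a proper component with abelian stabilizer.
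\end{proof}

\section{Quasi-Isometries of Rigid Pairs}\label{Rigid}

The goal of this section is the following theorem. It is proved by induction on the larger of the two depths.

\begin{theorem}\label{Control}
Every pattern-preserving quasi-isometry between rigid pairs is controlled.
\end{theorem}

We begin with $1$--ended groups, where the induction requires more general patterns.

\begin{lemma}\label{OneEnded}
Let $H,H'\in\TEH$ be $1$--ended and non-abelian, and assume Theorem \ref{Control} for their rigid vertices. Suppose $f:H\to H'$ preserves filling patterns made of lines and non-abelian cosets, and is controlled on the non-abelian members. Then $f$ is controlled.
\end{lemma}
\begin{proof}
We first refine the JSJ tree $T$ so that $f$ is controlled on every non-abelian vertex. Let $v$ be hanging, and realize $Q=H_v$ as a lattice acting on $\mathbb H^2$ whose cusps are the edges at $v$. For a member $Z$ with stabilizer $S$, let $K_Z$ be the convex hull of the limit set of $S\cap Q$ and of the cusps lying on axes of $S$. An edge lies on such an axis exactly when $Z$ goes arbitrarily far into $T$ on both of its sides. So the homeomorphism of circles induced by $f$ matches $K_Z$ with $K_{Z'}$.

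The non-empty $K_Z$ form finitely many $Q$-orbits. The cusps used for $K_Z$ form finitely many $(S\cap Q)$-orbits, and if $S\cap Q\neq1$ then each interval complementary to its limit set has cocompact stabilizer. Hence, modulo $S\cap Q$, the set $K_Z$ has finite area and finitely many boundary geodesics. Each of these covers a closed geodesic or joins two cusps. These data can be computed by folding \cite{KWM}, since the proof of Lemma \ref{Cosets}(3) computes the required intersections with cosets of edge groups.

Let $\mathcal A$ consist of all these boundary geodesics and of equivariant small horoballs at all cusps. Let $\Gamma$ have as vertices the ordered pairs $(\alpha,\beta)$ of distinct members of $\mathcal A$ that meet. Join $(\alpha,\beta)$ to $(\beta,\alpha)$. Join $(\alpha,\beta)$ to $(\alpha,\beta')$ if $\alpha$ connects two cusps, or if no geodesic in $\mathcal A$ separates $\beta$ from $\beta'$. The group $Q$ acts freely on the vertices with finitely many orbits. Edges have uniformly bounded length: a geodesic between cusps meets finitely many members, and otherwise distant $\beta,\beta'$ are separated by a translate of $\beta$ along $\alpha$. The pairs with a given first entry are connected, by induction on the number of separating geodesics. Since $\Gamma$ depends only on the cyclic order, Lemma \ref{Cosets}(4) shows that $f$ is controlled on the stabilizer of each component $N$ of $\bigcup\mathcal A$ which has more than one member.

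The convex hulls of the limit sets of these components have disjoint interiors, and are bounded by lifts of closed geodesics. Cut $\mathbb H^2$ along these lifts and along the isolated geodesics of $\mathcal A$. Replace $v$ by the bipartite tree of regions and cutting geodesics. Doing this at every hanging vertex gives a tree $\hat T$ which is preserved by $f$.

Each region either is the hull of some $N$, or meets no geodesic of $\mathcal A$. Consider a region of the second kind. It meets some $K_Z$, because an axis passes through it by Lemma \ref{Whitehead}. (If $\hat T$ is a point, use that the pattern is non-empty.) So it lies in $K_Z$, and comparing areas shows that its stabilizer is virtually contained in that of $Z$. By Lemma \ref{Cosets}(2), $f$ is controlled on it. Thus $f$ is controlled on $X_w$, say by $f_w$, for every non-abelian vertex $w$ of $\hat T$.

By Lemma \ref{Link} it remains to link these vertices. The Whitehead graph at an abelian vertex $a$ is connected. So it suffices to link $w_1$ and $w_2$ when $b_1,w_1,a,w_2,b_2$ are consecutive on the axis of an element $s$ stabilizing a member $Z$. Put $F=X_a$. Choose $p_i\in\pi_F(X_{b_i})$ and $p_i'\in\pi_{F'}(X_{b_i'})$. Lemmas \ref{Proj}(2) and \ref{Cosets}(3), applied in $X_{w_i}$, give $f_{w_i}(p_i)\approx p_i'$. We must bound $d(p_1',p_2')$.

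The half-space of $H$ beyond the edge $w_ib_i$ projects uniformly near $p_i$. Indeed, a shortest path from one of its points to that edge coset can come near $F$ only near $p_i$, so Lemma \ref{Proj}(1) applies. The same holds in $H'$. Translating by high powers of $s$, choose $z_i\in Z$ so deep in these half-spaces that their images lie deep in the corresponding half-spaces of $H'$. If the stabilizers of $Z'$ and $F'$ meet trivially, then $p_1'\approx p_2'$ by Lemma \ref{Cosets}(3). Otherwise $Z$ is non-abelian, and
$$p_i'\approx\pi_{F'}(f_Z(z_i))\approx f_Z(\pi_{F_Z}(z_i)),\qquad \pi_{F_Z}(z_i)\approx p_i.$$
This bounds $d(p_1',p_2')$ in terms of $d(p_1,p_2)$.
\end{proof}

Now let $(H,\F)$ be a rigid pair with infinitely many ends. Let $T$ be a minimal $H$-tree with trivial edge groups, whose vertex groups are trivial or $1$--ended. We call such vertices \emph{finite} and \emph{infinite}. The space $E$ of ends of $H$ consists of the ends of $T$ and the infinite vertices. The axes correspond to the lines of $\F$ which join distinct points of $E$. Uniformly many axes cross each edge, and distinct axes share uniformly many edges.

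If $v$ is infinite, Lemma \ref{Whitehead} shows that the stabilizer of each component of $\Wh(v)$ is not virtually cyclic. It acts freely with finitely many orbits and has at least quadratic growth. By the isoperimetric inequality of \cite{CSC},
\begin{equation}\label{Iso}
\text{a finite subset of $\Wh(v)$ has size computably bounded in terms of its edge boundary.}
\end{equation}

The next lemma is the unfolding argument of Whitehead and Stallings; compare \cite{Wil}.

\begin{lemma}\label{Unfold}
One can compute $T$ so that, for every edge $d$ at a vertex $v$, the graph $\Wh(v)\setminus d$ is connected if $v$ is finite, and has no finite component if $v$ is infinite.
\end{lemma}
\begin{proof}
Suppose $W$ is a finite proper component of $\Wh(v)\setminus d$. This can be detected by \eqref{Iso}. Let $1\ne h\in H_v$. If $hd\in W$, then the rest of the component of $\Wh(v)$ containing $W$ is infinite, connected and misses $hd$, which forces $hW\subsetneq W$. So $hd\notin W$, and hence $hW$ is disjoint from $W\cup\{d\}$.

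We may therefore equivariantly move the edges of $W$ to a new vertex joined to $v$, and then slide the new edge across $d$. This adds an orbit of edges and does not increase the translation lengths along the axes. Every edge lies on an axis, so these lengths bound the number of edge orbits, and the process stops.
\end{proof}

Fix such a tree. A \emph{cut} is a continuous function $U:E\to\Z/2$, taken modulo constants. Each edge $e$ defines a cut $U_e$, and these generate all cuts. Let $\partial U$ be the finite set of axes whose ends have different values. The \emph{weight} of $U$ is $|\partial U|$. A non-zero cut is \emph{irreducible} if it is not a sum of two cuts of smaller weight. This is modelled on the indecomposable cut sets of \cite{CMac}.

\begin{lemma}\label{Periodic}
Let $g\in H$ be hyperbolic on $T$, with ends $g^\pm$. Let $\phi:E\setminus\{g^\pm\}\to\Z/2$ be continuous, and agree on the two ends of every axis not ending at $g^\pm$. Then $\phi$ is constant. Moreover, every non-zero cut has weight at least $3$.
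\end{lemma}
\begin{proof}
The space $\partial H$ maps onto $E$ \cite{Bow}, and $\partial(H,\F)$ is obtained from $\partial H$ by identifying the two ends of each line in $\F$ \cite{Dah}. So $\phi$ gives a continuous function on the complement in $\partial(H,\F)$ of the fixed set of $g$. This is connected by Theorem \ref{NoCut}. It follows at once that there are no non-zero cuts of weight $0$ or $1$.

Suppose $\partial U=\{\ell_1,\ell_2\}$. Call two axes equivalent if they are equal or form the boundary of a cut. This is an invariant equivalence relation, so the group generated by the stabilizers of $\ell_1$ and $\ell_2$ preserves their class. A product $h$ of high powers of their generators is hyperbolic and stabilizes no member of $\F$. Choose a cut $V_0$ with boundary $\{\ell_1,h\ell_1\}$, and put $V=V_0+hV_0$ and $g=h^2$. Then $V$ vanishes near $g^\pm$ and $\partial V=\{\ell_1,g\ell_1\}$. The sum $\sum_{i\in\Z}g^iV$ is locally finite away from $g^\pm$ and its boundary telescopes, so it is constant. Therefore $\sum_{i\ge0}g^iV$, which differs from $\sum_{i<0}g^iV$ by a constant, extends continuously over both $g^\pm$. It is a cut of weight $1$, a contradiction.
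\end{proof}

\begin{lemma}\label{Irreducible}
For each $b$, one can compute finitely many orbits of cuts which contain all irreducible cuts of weight at most $b$.
\end{lemma}
\begin{proof}
Let $U$ be such a cut. Let $T_U$ be a minimal non-empty finite subtree such that $U$ is constant on each complementary branch. Every axis in $\partial U$ meets $T_U$. At a leaf of $T_U$ the branches take both values, so by Lemma \ref{Unfold} some axis in $\partial U$ meets $T_U$ in that leaf alone. Mark the branch points of $T_U$ and the vertices where an axis of $\partial U$ leaves $T_U$. At most $3b$ vertices are marked, including all leaves.

Let $\sigma$ be an oriented segment of $T_U$ without marked vertices. The \emph{state} of an edge of $\sigma$ records, for each axis through it, the value of $U$ at the backward end. There are uniformly many states modulo $H$. If $\sigma$ is long enough, it contains oriented edges $e$ and $ge$ with the same state which are so far apart that at most one axis contains both. Repeat the values of $U$ between $e$ and $ge$ periodically along the axis of $g$. An axis which enters or leaves between these edges is not in $\partial U$, and the states agree. So the periodic function satisfies the hypothesis of Lemma \ref{Periodic}, and $U$ is constant, say zero, between $e$ and $ge$.

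Write $U=U_1+U_2$, with the $U_i$ supported on the two sides. Both are non-zero, since each side contains a leaf. Their weights are at least $3$ and sum to at most $|\partial U|+2$. So $U$ is reducible, a contradiction. Hence $T_U$ has uniformly many edges.

At an infinite vertex $v\in T_U$, consider the finite set of branches whose value is not $U(v)$. Its boundary in $\Wh(v)$ consists of axes in $\partial U$ and axes through edges of $T_U$, so \eqref{Iso} bounds its size. Thus $U=\sum_{e\in D}U_e$ for a set $D$ of uniformly many edges meeting $T_U$. Discard any subset of $D$ with zero sum. If $D$ could be divided into two non-empty parts with no axis meeting both, the weights would add and $U$ would be reducible. So $D$ is connected by uniformly short segments of axes. This leaves a computable finite set of orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Control}]
If $H$ is $1$--ended, apply Lemma \ref{OneEnded} to the lines in $\F$. Otherwise choose trees $T,T'$ for $H,H'$ as above, and let $b$ bound the weights of all their edge cuts.

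Let $\Gamma$ have as vertices the irreducible cuts of weight at most $b$. The action of $H$ on them is free, since a non-trivial element cannot preserve a finite set of several axes. For an axis $\ell$, regard the vertices with $\ell$ in their boundary as subsets of $E$ containing a chosen end of $\ell$. Join two of them unless a third lies strictly between them under inclusion. These subsets form finitely many orbits under the stabilizer of $\ell$, and any two that are far apart along $\ell$ are strictly nested. So they span a connected subgraph, whose edges have uniformly bounded length.

The map $f$ induces a homeomorphism of ends which preserves the axes, and hence an isomorphism $\Gamma\to\Gamma'$. This is at finite distance from $f$, because a vertex $U$ is located at the coarse intersection of the lines in $\partial U$. By Lemmas \ref{Irreducible} and \ref{Cosets}(4), $f$ is controlled on each component $Y$ of $\Gamma$. Each axis belongs to one component, and the components are non-abelian.

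We claim that all axes through an edge $e$ belong to one component. Suppose $\partial U\subseteq\partial U_e$. Applying the leaf argument of Lemma \ref{Irreducible} to a minimal subtree containing $e$ shows that $U$ is $0$ or $U_e$. Now write $U_e$ as a sum of vertices of $\Gamma$ and group the terms by component. Each partial sum has boundary in $\partial U_e$, which proves the claim. Conversely, the end of that proof shows that the axes in the boundary of an irreducible cut are connected by chains of axes sharing edges.

So the axes of $Y$ form a subtree $T_Y$, and each edge lies in exactly one $T_Y$. The components $Y$ with $v\in T_Y$ correspond to the components of $\Wh(v)$. It remains to link those which meet at a vertex $v$ with $\Wh(v)$ disconnected.

Such a vertex is infinite, and $f$ takes $X_v$ near some $X_{v'}$ \cite{PW}. We have $v\in T_Y$ exactly when $Y$ and $X_v$ have unbounded coarse intersection. These intersections are cosets of the stabilizers of the components of $\Wh(v)$, so they are non-abelian, and $f$ is controlled on them by Lemma \ref{Cosets}(2). Together with the lines of $\F$ in $X_v$ they form a pattern preserved by $f$.

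This pattern is filling. Otherwise, use a splitting of $H_v$ to refine $T$, attaching all edges of each component of $\Wh(v)$ at one point, and collapse the old edges. The result contradicts that $\F$ is filling. By Lemma \ref{OneEnded} and induction, $f$ is controlled on $X_v$. By Lemma \ref{Cosets}(1) and (2), $f_Y\approx f_{X_v}$ along the intersection of $Y$ and $X_v$. So the components meeting at $v$ are linked, and Lemma \ref{Link} applies.
\end{proof}

Let $L(H,\F)$ be the group of pattern-preserving quasi-isometries of a rigid pair, modulo finite distance. Take its orbit of an ordered pair of distinct flats. By Theorem \ref{Control} the flats in each pair are uniformly close, so $H$ acts freely on this set with uniformly many orbits. Adding finitely many orbits of edges gives a connected locally finite graph $X(H,\F)$. The action of $L(H,\F)$ on it is uniformly close to the controlled representatives. A pointwise limit of its elements still preserves $\F$, so it is a closed group of automorphisms.

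We will use the following consequence of Losert's theorem \cite{Los}. If a totally disconnected locally compact group contains $\Z^n$ as a cocompact lattice, then it has a compact open normal subgroup, and $\Z^n$ has finite index in the quotient. This applies to the stabilizer $L_F$ of a flat in a closed group $L$ preserving a pattern of flats and containing the given group. Note that $L_F$ is open, since distinct flats have uniformly bounded coarse intersection. We write $K_F$ for such a compact open normal subgroup, chosen equivariantly.

\begin{corollary}\label{Affine}
Let $f$ be a controlled representative of a pattern-preserving quasi-isometry between rigid pairs. On each flat $F$ of the pattern, $f$ is uniformly close to an affine map whose linear part lies in a computable finite set.
\end{corollary}
\begin{proof}
Let $L=L(H,\F)$ and identify $F$ with $H_F=\Z^n$. The translation action of $H_F$ on $\mathbb R^n$ extends to an affine action of the finite extension $L_F/K_F$. Let $L_F^0\le L_F$ consist of the elements $l$ acting as translations $\tau(l)$. By cocompactness,
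$$\delta=\sup\{|l(x)-x-\tau(l)|:l\in L_F^0,\ x\in F\}$$
is finite. Given $l$ and $x$, let $t\in H_F$ take $x$ to $l(x)$. Then $tlt^{-1}l$ takes $x$ uniformly near $x+2(l(x)-x)$ and has translation $2\tau(l)$. So $2\delta\le\delta+C$ with $C$ uniform.

The abelian group $f^{-1}H'_{F'}f$ is a lattice in $L_F$. It centralizes a full lattice of translations, so it lies in $L_F^0$. Hence $f^{-1}$ is uniformly close on $F'$ to an affine map with linear part $h\mapsto\tau(f^{-1}hf)$. Its norm is uniformly bounded. Elements fixing a vertex of $X(H,\F)$ have $\tau=0$, so the index of $\Z^n$ in $\tau(L_F^0)$ is at most the number of $H_F$-orbits of vertices uniformly near $F$. This bounds the denominators.
\end{proof}

\section{Commensurability}\label{Comm}

In this section we replace quasi-isometries of rigid pairs by commensurations. Let $L$ be a group of automorphisms of a connected locally finite graph $X$. Let $G,G'\le L$ be torsion-free and act freely with finitely many orbits on the vertices, with $G\in\TEH$. We identify $X$ coarsely with $G$. No computability is needed here.

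A map from a subset of $X$ to $X$ is \emph{$r$-local} if it agrees with an element of $L$ on each subset of diameter at most $r$. Let $L^{(r)}$ be the set of $r$-local maps $X\to X$. Since $G$ is finitely presented, for large $r$ these are automorphisms, and they form a closed group.

\begin{theorem}\label{Leighton}
For all large $r$ there is a non-empty finite right $G$-set $\Omega$ with an equivariant map $\Omega\to G'\backslash L^{(r)}$ which is \emph{balanced}: for every non-empty $B\subset X$ of diameter at most $r$, all fibers of
$$\Omega\to G'\backslash\{l|_B:l\in L\}$$
have the same size.
\end{theorem}

Each map $\phi$ representing a point of $\Omega$ conjugates a finite index subgroup of $G$ to one of $G'$. Balance says that $\Omega$ locally imitates Haar measure, an idea due to Woodhouse for trees with fins \cite{Woo}. Replacing $L$ by $L^{(r)}$ does not change the statement, so we assume $L=L^{(r)}$.

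We use the following construction twice. Suppose a group acts with finitely many orbits on $W\subseteq X$ and on a tree $T$, and that stabilizers of points of $W$ have finite orbits on $T$. Equivariantly choose finite subtrees $T_x$ covering $T$, for $x\in W$, so large that those indexed by any set of diameter at most $r$ have a common vertex. Put $W^v=\{x:v\in T_x\}$, and $W^e=W^v\cap W^w$ for $e=vw$. Then $r$-local maps on the $W^v$ which agree on the $W^e$ define an $r$-local map on $W$.

\begin{lemma}\label{Cutoff}
Suppose $G$ is non-abelian, and let $\rho$ be a metric on a compactification of $X$ as in Lemma \ref{Proj}(3). If $Y_0,Y_1\subset X$ and $\rho(Y_0,Y_1)>0$, there is a finite set $B$ with the following property. For every $u\in L$ fixing $B$ pointwise, some element of $L$ is the identity on $Y_0$ and equals $u$ on $Y_1$.
\end{lemma}
\begin{proof}
We first recall an argument of Kitchens \cite{Kit}. Let $1\ne c\in G$, let $D\subset X$ be finite, and put $D_i=c^iD$. The pointwise stabilizer of $D_{-m}\cup\dots\cup D_{-1}$ has finitely many restrictions to $D_0$. This set decreases with $m$, so it is constant from some $m$ on. Suppose a map agrees with $l\in L$ on $D_j\cup\dots\cup D_{i-1}$, and with $l_1\in L$ on $D_{i-m}\cup\dots\cup D_i$. Then $l^{-1}l_1$ agrees on $D_i$ with some $k\in L$ fixing the first set, and the map agrees with $lk$ on both sets. Since $L$ is closed, for large $r_1$ every $r_1$-local map on $\bigcup D_i$ extends to an element of $L$.

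Now let $J$ be a group in the hierarchy of Theorem \ref{Messerla}(2), and let $W\subseteq X$ be a finite union of $J$-orbits. We prove, for all $r$ and all $Y_0,Y_1\subset W$, the version of the lemma which asks only for an $r$-local map on $W$. The case $J=G$ is the lemma. If $J$ is terminal, $W$ has at most one limit point. So one of the $Y_i$ is finite, and we may take it as $B$ and use $u$ or the identity.

Otherwise use the splitting of $J$ to decompose $W$, with $r$ large enough that $W$ is $r$-connected. Fix $x_0\in W$. For an edge $e$ outside $T_{x_0}$, let $\mathcal H_e$ be the union of the $W^v$ beyond $e$. Each point lies in finitely many $\mathcal H_e$. Since $J$ is undistorted, each point of $\mathcal H_e$ is joined within $\mathcal H_e$ to $W^e$ by a quasi-geodesic with fixed constants. The set $W^e$ is finite or a quasi-geodesic, again with fixed constants. So the $\rho$-diameters of the $\mathcal H_e$ tend to zero.

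Choose a finite subtree $T_0\supseteq T_{x_0}$ outside which these diameters are less than $\rho(Y_0,Y_1)/3$. For each edge $e$ leaving $T_0$, add $\mathcal H_e$ to $Y_i$ if it meets $Y_i$. The two sets remain at positive distance. The union of the $W^e$ with $e\subset T_0$ has countable closure. Choose $0<\theta<\rho(Y_0,Y_1)$ which is not a value of $\rho(\cdot,Y_0)$ on this closure. Add each point of the union to $Y_0$ if its distance from $Y_0$ is less than $\theta$, and otherwise to $Y_1$. The sets are still at positive distance.

Choose $r_1\ge r$ so that the first paragraph applies to all $W^e$. By induction there is a finite $B$ such that each $u$ fixing $B$ gives $r_1$-local maps on the $W^v$, $v\in T_0$, with the required values on $Y_0$ and $Y_1$. They agree on $W^e$ for $e\subset T_0$. For an edge $e$ leaving $T_0$, extend over $\mathcal H_e$ by the identity or $u$ if it was added to $Y_0$ or $Y_1$. Otherwise use any element of $L$ extending the map on $W^e$.
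\end{proof}

Let $\F$ be a non-empty $L$-invariant pattern of flats containing those of rank at least two. Choose $L$-equivariantly sets $X^F$, at finite Hausdorff distance from $F\in\F$, which cover $X$. The next lemma makes all flats periodic at once.

\begin{lemma}\label{Flats}
There are $\phi_*\in L$, a subgroup $L_*\le L$ containing $G$ and $\phi_*^{-1}G'\phi_*$, and finite index subgroups $A_F\le G_F$ such that:
\begin{enumerate}
\item $L_*$ and $L$ have the same restrictions to sets of diameter at most $r$;
\item each $l\in L_*$ conjugates the action of $A_F$ on $X^F$ to that of $A_{lF}$ on $X^{lF}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Equivariantly choose finite index normal subgroups $M_F$ of $L_F/K_F$ lying in the images of both $G_F$ and $G'_F$. For an integer $N$, let $A_F\le G_F$ and $A'_F\le G'_F$ be the lifts of $NM_F$. Say $\phi\in L$ is \emph{periodic on $F$} if it conjugates the action of $A_F$ on $X^F$ to that of $A'_{\phi F}$ on $X^{\phi F}$.

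Fix $F$ and a finite set $B_F$. We claim that if $N$ is sufficiently divisible, then for every $\phi\in L$ there is $u\in K_F$ fixing $B_F$ with $\phi u$ periodic on $F$. Only the double coset of $\phi$ under $G'$ and the stabilizer of $B_F$ in $K_F$ matters. There are finitely many of these, so we may fix $\phi$.

Let $X^+\supseteq X^F\cup B_F$ be an $L_F$-invariant finite neighborhood of $F$, and let $K$ be the group induced by $K_F$ on $X^+$. Lift $M_F$ to $G_F$ and to $\phi^{-1}G'_{\phi F}\phi$, giving actions $\alpha$ and $\alpha'$ on $X^+$. The action $\alpha\sqcup\alpha'$ on two copies of $X^+$ normalizes the profinite group $K\wr\Z/2$. The resulting action of $M_F$ on this group is expansive, since $X^+$ has finitely many orbits. By a theorem of Kitchens and Schmidt \cite[Section 7]{KS}, periodic points are dense for an expansive action of $\Z^n$ by automorphisms of a profinite group. A periodic point close to the swap of the two copies gives $u$ fixing $B_F$ with $u\alpha(m)=\alpha'(m)u$ for $m\in NM_F$. This proves the claim.

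Next we show that, for one $N$, every $l\in L$ agrees on any set $B$ of diameter at most $r$ with an element periodic on all flats. If $G$ is abelian this is the claim. Otherwise list the flats as $F_1,F_2,\dots$ in order of distance from a point $x\in B$. For $j<k$ the projection of $F_j$ to $F_k$ is near that of $x$. If it were not, a shortest path from $x$ to $F_j$ would follow $F_k$ for a long time, and $F_k$ would be closer.

So for each orbit representative $F$ there is a set $Y_F$, with bounded projection to $F$, with the following property. For all $B$ and $k$, some element of $G$ carries $F_k$ to its representative $F$ and carries $B\cup\bigcup_{j<k}X^{F_j}$ into $Y_F$. By Lemma \ref{Proj}(3), Lemma \ref{Cutoff} applies to $Y_F$ and $X^F\setminus Y_F$. Let $B_F$ contain the resulting finite set and the finite set $X^F\cap Y_F$, and choose $N$ by the claim.

Starting with $l$, we can now make the map periodic on $F_k$ without changing it on $B$ or on the earlier $X^{F_j}$. The $X^F$ cover $X$, so these maps converge to the required element. Let $\phi_*$ be one such element, and let $L_*$ be the group of all elements satisfying (2). Then $\phi_*L_*$ is the set of elements periodic on all flats, which gives (1).
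\end{proof}

\begin{proof}[Proof of Theorem \ref{Leighton}]
We use two observations. First, suppose an isometry normalizes a free action of a finitely generated group with finitely many orbits. If it fixes a sufficiently large ball, then it commutes with the generators and is trivial. Second, let $C\subseteq C_1$ be finite subsets of an $L$-set containing $X$, with $C$ meeting $X$. Since $G'$ acts freely, the restriction map $G'\backslash\{l|_{C_1}\}\to G'\backslash\{l|_C\}$ has all fibers of one size, namely the index of the pointwise stabilizers.

If $G$ is trivial, take $\Omega=L$. If $G$ is abelian and infinite, Lemma \ref{Flats} and the first observation reduce to discrete $L$, and we take $\Omega=G'\backslash L$. We treat free groups next, then closed surface groups, and then the rest by induction on depth.

We need an action of $L$ on a tree $T$ whose vertex groups in $G$ have already been treated. If $G$ has infinitely many ends, $X$ is accessible, and we use an invariant structure tree with finite edge groups and vertex groups having at most one end \cite{TW}. If $G$ is $1$--ended and not a surface group, we use the JSJ tree.

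If $G$ is a surface group, the kernel of the action of $L$ on the circle is compact. It is also open, because profinite groups of homeomorphisms of the circle are finite. So an open normal subgroup $L_0$ of finite index maps onto a surface group with compact kernel, and acts on the tree dual to a simple closed curve. After increasing $r$ we have $L_0=L_0^{(r)}$. It suffices to treat $L_0$. Indeed, apply the theorem to $G\cap L_0$ and $l^{-1}G'l\cap L_0$ for each coset $lL_0$, compose with $l$, take copies so that the sets have equal size, and induce their union up to $G$.

In each case decompose $X$ into sets $X^v$ and $X^e$, equivariantly under $L$. Let $\F$ consist of the flats of rank at least two and the flats containing infinite edge cosets. Choose the $X^F$ to contain the corresponding $X^e$. If $\F$ is non-empty, replace $L$ and $G'$ by the groups from Lemma \ref{Flats}. An element stabilizing $e$ now normalizes the action of $A_F\cap G_e$ on $X^e$. By the first observation, the restriction of an element of $L$ to $X^e$ is determined by the image of $e$ and its values on a ball of fixed radius in $X^e$. This is also clear when $X^e$ is finite. In particular
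$$\Omega^e=G'\backslash\{l|_{X^e\cup\{v,w\}}:l\in L\},\qquad e=vw,$$
is finite.

For a vertex $v$, form a graph $\hat X^v$ on $X^v\sqcup\bigsqcup_{e\ni v}X^e\times\{e\}$ by joining points within a large fixed distance in $X$. Choose $l\in L$ with $lv$ in each $G'$-orbit of $Lv$. Apply the theorem, with a large radius, to $L_v$, $G_v$ and $l^{-1}G'_{lv}l$ acting on $\hat X^v$, and compose with $l$. Taking a union of copies gives a finite $G_v$-set $\Omega_v$, labelled by $G'$-classes of maps $\hat X^v\to\hat X^{lv}$ which locally agree with $L$. By the second observation, the numbers of copies can be chosen so that $\Omega_v$ is balanced for all small sets at once.

On $X^e\times\{e\}$, the elements of $L$ which agree with a label on adjacent large balls have the same restriction to all of $X^e$. So the labels define a $G_e$-map $\Omega_v\to\Omega^e$. By balance, its fibers have equal size.

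Since $G$ is LERF, it has a finite index normal subgroup $G_0$ such that $G_0\cap G_v$ acts trivially on $\Omega_v$ for each orbit representative $v$. Replace $\Omega_v$ by $\Omega_v\times G/G_0$, and take copies so that all these sets have one size. For $e=vw$, both $\Omega_v$ and $\Omega_w$ are now free $G_e/(G_e\cap G_0)$-sets with fibers of the same size over $\Omega^e$. They are therefore isomorphic over $\Omega^e$.

Choose these isomorphisms equivariantly over $T$, and let $\Omega$ be the finite $G$-set of compatible families $(\omega_v)$. Working outward in $T$, the labels of a family have representatives which agree exactly on the $X^e$. These are unique up to one element of $G'$, because $G'$ acts freely. They define a point of $G'\backslash L^{(r)}$. Every set of diameter at most $r$ lies in some $X^v$, so $\Omega$ is balanced.
\end{proof}

The following corollary completes the proof of Theorem \ref{RigidIntro}.

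\begin{corollary}\label{Commensuration}
Let $f:(H,\F)\to(H',\F')$ be a pattern-preserving quasi-isometry of rigid pairs. Let $L\le L(H,\F)$ contain $H$ and $f^{-1}H'f$, and let $F_0\in\F$. There is $\phi\in L(H,\F)$ such that $f\phi$ is at finite distance from a commensuration. Up to finite distance, $\phi$ agrees on each flat of $\F$ with an element of $L$, and on $F_0$ with the identity.
\end{corollary}
\begin{proof}
Apply Theorem \ref{Leighton} to $X(H,\F)$. By balance, some label $\phi$ is the identity on a large ball centered on $F_0$. The groups $K_F$ for $L(H,\F)$ are open. So if $r$ is large, the elements of $L$ which agree with $\phi$ on successive balls along $F$ lie in one coset of $K_F$. The same holds for $\phi^{-1}$.
\end{proof}

\section{The Classification}\label{Class}

Let $G,G'$ be as in Theorem \ref{Classification}, with JSJ trees $T,T'$. We write $G_v$ and $G_e$ for stabilizers in either tree. An edge is rigid or hanging according to its non-abelian endpoint. Put $V_e=G_e\otimes\mathbb R$, and $V_v=G_v\otimes\mathbb R$ for abelian $v$.

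\begin{definition}[Matching system]
A \emph{match} $(e,e',\lambda)$ consists of two edges of $T\sqcup T'$ of the same kind and a linear isomorphism $\lambda:V_e\to V_{e'}$. For hanging edges, $\lambda$ is taken up to positive scalars. A \emph{matching system} $\M$ is a set of matches which is closed under composition and inversion, contains those given by conjugation in $G$ and $G'$, and is finite modulo composition with these on both sides. It \emph{joins} the trees if it contains a match from $T$ to $T'$.
\end{definition}

Let $v$ be abelian. Two edges $\epsilon,\epsilon_1$ at $v$ are in the same \emph{class} if $V_\epsilon=V_{\epsilon_1}$ and $(\epsilon,\epsilon_1,\mathrm{id})\in\M$. A class $c$ is a union of $G_v$-orbits with a common subspace $V_c$. Its edge cosets give a periodic multiset in $V_v/V_c$, whose density is a Haar measure $m_c$. If $V_c=V_v$, then $m_c$ is the number of edges in $c$. These densities generalize the cylinder numbers of \cite{SW}. Linear maps at abelian vertices also appear in Cashen's classification of tubular groups \cite{Cas}.

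\begin{definition}[Extension]\label{Extends}
Let $(e,e',\lambda)\in\M$, and let $v,v'$ be corresponding endpoints. The match \emph{extends at $v$} if the following holds.
\begin{enumerate}
\item For $v$ rigid: some commensuration from $G_v$ to $G_{v'}$ matches the incident edge groups bijectively up to finite index, induces only matches in $\M$, and induces the given match.
\item For $v$ hanging: orient the universal covers of the surfaces so that $\lambda$ preserves the boundary orientations. Then every edge at $v$ has an orientation-preserving match in $\M$ with an edge at $v'$, and conversely.
\item For $v$ abelian: there are a linear isomorphism $B:V_v\to V_{v'}$ inducing $\lambda$, and a bijection $c\mapsto c'$ of classes, such that $(\epsilon,\epsilon',B|_{V_c})\in\M$ for $\epsilon\in c$, $\epsilon'\in c'$, and $B_*m_c=m_{c'}$.
\end{enumerate}
\end{definition}

An \emph{$\M$-map} is a quasi-isometry $X_v\to X_{v'}$ which preserves the patterns of edge cosets and induces a match in $\M$ on each edge $\epsilon$. For rigid $\epsilon$ this means that it is within bounded distance of an affine map with that linear part, independently of $\epsilon$. For hanging $\epsilon$ the match records the effect on orientation.

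\begin{lemma}\label{RigidVertex}
At a rigid vertex, a match extends if and only if it is induced by an $\M$-map. This is decidable when the rigid matches of $\M$ are given by rational matrices.
\end{lemma}
\begin{proof}
A commensuration as in Definition \ref{Extends} is an $\M$-map. For the converse, apply Corollary \ref{Commensuration} to the group of $\M$-maps from $X_v$ to itself.

If the match extends, a search finds the commensuration. On the other hand, by Theorem \ref{Control} and Corollary \ref{Affine}, an $\M$-map can be taken to be a uniform quasi-isometry which is uniformly close to affine on every edge coset. Translating by $G_{e'}$, it sends a base point uniformly near a base point. Given its value at one point of an edge coset, there are finitely many choices for the image edge and the match. So the conditions on the map, and on its quasi-inverse, can be tested on each ball. By K\"onig's lemma, if no such map exists then the test fails on some ball. We run the two searches together.
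\end{proof}

\begin{lemma}\label{AbelianVertex}
At an abelian vertex, a match extends if and only if it is induced by an $\M$-map, and the map can then be taken at finite distance from $B$. This is decidable when the rigid matches are given by rational matrices.
\end{lemma}
\begin{proof}
Let $f$ be an $\M$-map. Parallel edge cosets have parallel images, with the same linear part or orientation. So $f$ induces a bijection of classes. A subsequence of the maps $f(nx)/n$ converges to a bi-Lipschitz map $f_\infty:V_v\to V_{v'}$. It takes cosets of $V_c$ to cosets of $V_{c'}$, with the prescribed linear part or orientation. Since $f$ is a bijection on edges, the induced map of quotients takes $m_c$ to $m_{c'}$. By Rademacher's theorem $f_\infty$ has a derivative $B$ at some point. The quotient maps are then differentiable at the images of that point, and $B$ has the required properties.

Conversely, suppose $B$ is given. The multisets $B(c)$ and $c'$ are periodic with equal density. Cutting fundamental domains into equal parts gives two tilings, indexed by $c$ and $c'$, by bounded tiles of one volume. Hall's marriage theorem gives a bijection $c\to c'$ pairing overlapping tiles. After exchanging two values it takes $e$ to $e'$. These bijections make $B$ an $\M$-map.

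For each bijection of classes and choice of matches, the conditions on $B$ are linear equations, sign conditions, and prescribed rational values for the absolute determinants on the $V_v/V_c$. Their solvability over $\mathbb R$ is decidable by Tarski's theorem.
\end{proof}

The flexibility of hanging vertices goes back to Behrstock and Neumann \cite{BN}, and versions of the next lemma appear in \cite{Mal,CMar}. We include a proof of the form we need.

\begin{lemma}\label{HangingVertex}
At a hanging vertex, a match induced by an $\M$-map extends. Conversely, suppose $(e,e',\lambda)$ extends. Prescribe a slope for $e$, and a slope for each match in $\M$, from a finite set of positive numbers. Then some $\M$-map inducing $(e,e',\lambda)$ is within bounded distance of an affine map with the prescribed slope on every edge coset.
\end{lemma}
\begin{proof}
An $\M$-map induces a homeomorphism of the circles at infinity, which gives the first statement.

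For the converse, model both universal covers by planar trivalent trees, rooted on the lines $e$ and $e'$. Their ends form linearly ordered Cantor sets, whose gaps are the other boundary lines. Color the positively oriented lines by their $\M$-equivalence classes. By hypothesis the same finite set of colors occurs on both sides.

A \emph{cone} is the set of ends below a vertex. In each cone choose an interior gap of each color, at bounded depth below its vertex. Call an interval \emph{good} if it is a cone, or one of the two parts of a cone cut at a chosen gap. Its \emph{location} is the vertex of that cone.

We construct matched partitions into good intervals, starting from the whole sets. Given matched intervals $I,I'$, divide them into the same number of strictly deeper cones $C_0,\dots,C_m$ and $C_0',\dots,C_m'$. The depths of the first and last cones can be prescribed, provided they are large enough. Let $c_i$ and $c_i'$ be the colors of the gaps just before $C_i$ and $C_i'$. For $1\le i\le m$, cut $C_i$ at its gap of color $c_i'$, and cut $C_{i-1}'$ at its gap of color $c_i$. Both partitions now have gap colors $c_1,c_1',\dots,c_m,c_m'$, and we match their pieces in order.

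It remains to prescribe the depths. Suppose an endpoint of a gap first occurs as an endpoint of matched intervals at depths $d$ and $d'$. Let $s$ be the slope for that pair of lines, measured in the tree metrics. After $j$ more steps use depths $d+jD$ and $d'+\lfloor sjD\rfloor$, where $D$ is a large constant. Each step can then be made with boundedly many pieces and a bounded increase in depth.

The locations give a quasi-isometry from the tree of intervals to each of the two trees. Indeed, depth increases by a positive bounded amount at each step, and distinct pieces of an interval are separated by a gap at bounded depth below its location. The composite matches all boundary lines by color and has the prescribed slopes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Classification}]
Suppose the groups are quasi-isometric. Let $\M$ consist of all matches induced by quasi-isometries from either group to either group. By Theorem \ref{JSJ} and Corollary \ref{Affine}, this is a matching system joining the trees. By Lemma \ref{Cosets}(1), each quasi-isometry is within one bounded distance of its controlled representatives on all rigid vertices. So it restricts to an $\M$-map at every vertex, and the three lemmas show that every match extends.

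Conversely, let $\M$ be given. For each of the finitely many orbits of matches, choose $\M$-maps at the abelian endpoint and at any rigid endpoint, coming from a linear map and a commensuration. For a hanging match, the chosen linear map determines a slope.

Start with a match from $T$ to $T'$ and its map at the abelian endpoint, and work outward. On reaching a rigid or abelian vertex across an edge, use the chosen map for the match on that edge. On reaching a hanging vertex, use Lemma \ref{HangingVertex}. Here the slope on the incoming edge is that of the preceding linear map, and the other slopes are those determined by the matches. In every case the two maps on an edge have the same linear part. After a translation by the image edge group, they agree up to bounded error.

Modulo the group actions only finitely many vertex maps are needed, so all constants are bounded. The edge bijections give an isomorphism $T\to T'$. The vertex maps and their inverses therefore combine to mutually quasi-inverse coarsely Lipschitz maps between $G$ and $G'$.
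\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
The groups are residually finite, so their word problems are solvable. Search for a finite index subgroup with a presentation built from free abelian groups by amalgams and HNN extensions over cyclic groups. Such a presentation certifies that it is torsion-free. Search also for a certificate that it is hyperbolic relative to abelian subgroups \cite{DG}. By Theorem \ref{Messerla} this succeeds, and we may assume that both groups are in $\TEH$.

Compute the Grushko decompositions. By \cite{PW} it remains to compare $1$--ended factors. Abelian groups are classified by rank. Closed hyperbolic surface groups form one class, and are recognized from the JSJ decomposition.

For the other groups, Corollary \ref{Affine} gives a computable finite set of orbits of rational matches which contains the system used in the first half of the last proof. List the subsets which are matching systems joining the trees. For each one, decide whether all matches extend, by Lemmas \ref{RigidVertex} and \ref{AbelianVertex} and a finite check at hanging vertices. By Theorem \ref{Classification}, the groups are quasi-isometric exactly when one of these subsets passes.
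\end{proof}

We finish with an example. Put $a_1=ke_1$, $a_2=e_2$ and $a_3=e_3$ in $\Z^3$, and let
$$G_k=\langle\, \Z^3,\ t_i,x_i,y_i \mid [t_i,a_i]=[x_i,y_i],\ i=1,2,3\,\rangle .$$
Its JSJ decomposition has one abelian vertex and three hanging twice-punctured tori. The map to $\Z^3*\langle t\rangle$ given by $t_i,x_i\mapsto t$ and $y_i\mapsto a_i$ is injective on $\Z^3$ and has non-abelian image on each surface. So $G_k$ is a limit group \cite{BF}.

\begin{corollary}\label{Irrational}
The limit groups $G_k$, $k\ge1$, are all quasi-isometric. If $k$ is not a square, every linear map $B$ at an abelian vertex in a matching of $G_1$ with $G_k$ is irrational, and the two groups are not commensurable.
\end{corollary}
\begin{proof}
Write $Ba_i=s_ia'_{\sigma(i)}$ for a permutation $\sigma$. The edge cosets parallel to $a_i$ have total density twice the contraction of the volume form with $a_i$. So $B$ preserves these densities exactly when $|s_i|=|\det B|=k|s_1s_2s_3|$ for all $i$, that is, when $|s_i|=k^{-1/2}$. Every permutation and choice of signs is allowed, so the set of all matches satisfies Theorem \ref{Classification}. A commensuration would give a rational $B$.
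\end{proof}

\end{document}
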